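\documentclass[10pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[all]{xy}

\newtheorem*{main}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\Qp{\mathbb{Q}_p}
\def\Zp{\mathbb{Z}_p}
\def\Fp{\mathbb{F}_p}
\def\Cp{\mathbb{C}_p}
\def\Qpb{\overline{\mathbb{Q}}_p}
\def\O{\mathcal{O}}
\def\Oh{\widehat{\mathcal{O}}}
\def\D{\mathcal{D}}
\def\E{\mathcal{E}}
\def\Y{\mathcal{Y}}
\def\Ig{\mathrm{Igs}}
\def\Fl{\mathcal{F}\ell}
\def\Bun{\mathrm{Bun}}
\def\Gpl{\Gamma^{\mathrm{pl}}}
\def\cyc{\mathrm{cyc}}
\def\un{\mathbf{1}}
\def\dia{\diamondsuit}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Spa}{Spa}
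\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\iHom}{\underline{Hom}}

\begin{document}

\title{The local plectic conjecture for $p$-adic coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Galois action at $p$ on the $p$-adic cohomology groups of a Shimura variety to the local plectic group, as predicted by Nekov\'a\v r and Scholl. This is done integrally, for every prime, every level and for completed cohomology, for the varieties of abelian type that admit an Igusa stack and satisfy the usual condition on the centre. With coefficients in $\Qp$, each partial Galois action is de Rham, with the expected bounds on its weights.
\end{abstract}

\maketitle

\section*{Introduction}

This article constructs the plectic symmetries of the cohomology of Shimura varieties at a prime $p$, for $p$-adic coefficients.

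Let $F$ be a finite \'etale $\Qp$-algebra. Its plectic group is
$$
\Gpl=\Aut_F(F\otimes_{\Qp}\Qpb)\supset \Gal(\Qpb/\Qp).
$$
If $F$ is a field of degree $d$, it is isomorphic to $\Gal(\overline F/F)^d\rtimes\mathfrak S_d$. Nekov\'a\v r and Scholl \cite{NS} conjectured that, when the group of a Shimura datum is a restriction of scalars, the Galois action on the cohomology extends to the stabilizer of the Hodge cocharacter in the analogous global group. The local conjecture is the restriction of this statement to the decomposition groups at $p$. For $p$-adic coefficients it is the case in which $p$-adic Hodge theory and Selmer conditions appear.

\begin{main}
Let $(\mathsf G,\mathsf X)$ be a Shimura datum. Assume either that it is of Hodge type, or that it is of abelian type, with compact Shimura varieties and with $Z_{\mathsf G}(\Q)$ discrete in $Z_{\mathsf G}(\mathbb A_f)$. Let $p$ be any prime and suppose $\mathsf G_{\Qp}=\Res_{F/\Qp}H$. Let $E$ be a completion of the reflex field above $p$, and $\Gpl_\mu$ the stabilizer of the Hodge cocharacter. Fix a neat level $K^p$ away from $p$ and an arbitrary level $K$ at $p$.
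\begin{enumerate}
\item For every finitely generated $\Zp$-module $M$ with a continuous action of $K$, the action of $\Gal(\Qpb/E)$ on $H^k(\mathrm{Sh}_{K^pK,\Qpb},M)$ extends to a continuous action of $\Gpl_\mu$. These actions are functorial in $M$ and compatible with cup products and Hecke operators. They induce an action of $\Gpl_\mu\times\mathsf G(\Qp)$ on completed cohomology.
\item Write the flag variety over $\Qpb$ as $\prod_i\Fl_i$, where $i$ runs through the homomorphisms $F\to\Qpb$. The $i$-th partial Galois action on $H^k(\mathrm{Sh}_{K^pK,\Qpb},\Qp)$ is de Rham, and its Hodge--Tate decomposition involves only the $\Cp(-j)$ with $0\le j\le\dim\Fl_i$.
\end{enumerate}
\end{main}

This covers the compact Shimura varieties attached to unitary groups, special orthogonal groups and adjoint quaternionic groups over totally real fields. We also treat the Hilbert and Hilbert--Siegel modular varieties, for every $p$, after enlarging their set of connected components (Corollary \ref{hilbert}).

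Separating the legs of a shtuka to obtain plectic symmetries is the method of Li-Huerta. He proved the conjecture over function fields \cite{LH1}, and its local form with $\ell$-adic coefficients, $\ell\ne p$, for local Shimura varieties and basic loci \cite{LH2}. Daniels, van Hoften, Kim and Zhang use Igusa stacks to treat Shimura varieties of abelian type at split primes, again for $\ell\neq p$ \cite{DHKZ2}. To our knowledge, work on the case $\ell\ne p$ has also been announced by Feng, Tamiozzo and Zhang. For $\ell=p$ the closest work is that of Jiang and Pan \cite{JP} on Hilbert modular varieties. They introduce partial Sen operators, and construct a plectic action on the locally analytic completed cohomology after localization. Our construction is geometric and includes the torsion. It needs no localization and uses no Galois representations attached to automorphic forms.

\medskip

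Here is the idea. In Fargues' comparison of the Lubin--Tate and Drinfeld towers \cite{Fa}, a point of infinite level is reconstructed from data modulo $p$, taken up to isogeny, together with a filtration. The global form of this description is Scholze's fibre product formula, which is the left square below:
$$
\xymatrix@C=12mm{
\mathrm{Sh}_{K^p}\ar[r]^{\pi_{HT}}\ar[d] & \Fl\ar[d] && \Y_K\ar[r]^{\pi}\ar[d] & P_K\ar[d]\ar[r]^{b} & S\\
\Ig\ar[r] & \Bun && \Ig\ar[r] & \Bun
}
$$
Here $\Fl$ parametrizes modifications of the trivial bundle at a point of the Fargues--Fontaine curve. On the curve attached to $F$, this is a modification at $d=[F:\Qp]$ conjugate points. The stack $\Ig$ does not depend on these points. We may therefore move them independently over a base $S$, and we obtain the right square. The family $\Y_K\to S$ has the Shimura variety as one fibre, and the plectic action will be its monodromy.

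One has to show that the cohomology of this family is locally constant. Its general fibre is given only as a diamond, built from $d$ unrelated untilts, so the finiteness theorems for rigid spaces do not apply. The key point is that $P_K\to\Bun\times S$ is a composite of maps each of which involves at most one untilt, and is smooth for that untilt. Mann's coefficients \cite{Ma} do not depend on an untilt. In his formalism, a local finiteness property of the direct image under $\pi_{HT}$ can thus be descended to $\Bun$ and pulled back to the whole of $P_K$. This way of proving finiteness by duality follows Hansen and Mann \cite{HaM}. The same smoothness, used for one leg at a time, gives the Hodge--Tate weights.

\medskip

{\it Prerequisites: We use diamonds \cite{Sch} and $\Bun_G$ \cite{FS} freely. The results needed on Igusa stacks and on the six functors are stated in Sections \ref{notation} and \ref{six}.}

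\medskip

{\it Warnings: We do not prove the global plectic conjecture. The action is constructed on cohomology groups, and we make no claim about a homotopy coherent action on the complex.}

\section{Notation concerning the plectic group and the towers}\label{notation}

\subsection{The plectic group}

Let $H$ be a connected reductive group over the finite \'etale $\Qp$-algebra $F$. Put $G=\Res_{F/\Qp}H$ and $I=\mathrm{Hom}(F,\Qpb)$, and let $d=|I|$. Then $F\otimes\Qpb=\prod_{i\in I}\Qpb$ and $G_{\Qpb}=\prod_iH_i$.

Fix a conjugacy class $\mu=(\mu_i)_i$ of minuscule cocharacters of $G_{\Qpb}$, with field of definition $E$. It is also a conjugacy class of cocharacters of $H$ over the $F$-algebra $F\otimes\Qpb$, so $\Gpl$ acts on such classes. Let $\Gpl_\mu$ be the stabilizer of $\mu$. We write $\Gamma_L=\Gal(\Qpb/L)$, so that $\Gpl_\mu\cap\Gamma_{\Qp}=\Gamma_E$.

The letter $L$ always denotes a finite Galois extension of $\Qp$ which contains every $i(F)$ and splits every $H_i$. Then $\Gamma_L^I$ is an open normal subgroup of $\Gpl$ contained in $\Gpl_\mu$, and $\Gamma_L$ sits in it diagonally. The \emph{partial Galois actions} are the actions of its factors.

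\subsection{Towers}

For a perfectoid space $T$ over $\Fp$, let $X_T$ be the Fargues--Fontaine curve attached to $\Qp$, and $X_{T,F}=X_T\otimes_{\Qp}F$. A $G$-bundle on $X_T$ is the same as an $H$-bundle on $X_{T,F}$. We write $\Bun$ for their stack. A modification $\E\dashrightarrow\E'$ along a divisor of degree one with local equation $\xi$ is \emph{of type $\mu$} if, at each geometric point and in a suitable trivialization, the lattice of $\E'$ is $\mu(\xi)^{-1}$ times that of $\E$.

The modifications of type $\mu$ of the trivial bundle at an untilt form the diamond of a flag variety $\Fl$ over $E$ \cite[Theorem 3.4.5]{CS}. Over $L$ we have $\Fl=\prod_i\Fl_i$, and we put $n_i=\dim\Fl_i$. Let $\phi$ denote the absolute Frobenius. Untilts which differ by $\phi$ define the same divisor, so $\Fl^\dia\to\Bun$ factors through the quotient by $G(\Qp)\times\phi^\Z$.

The image of this map is an open substack $\Bun_\mu$. It is defined by two conditions: the Kottwitz invariant has the value prescribed by $\mu$, and the Harder--Narasimhan point is at most the Galois average $\mu^\diamond$ (\cite[Proposition 3.5.3]{CS}, \cite{Ra}).

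\begin{defi}\label{tower}
A \emph{tower} for $(G,\mu)$ is a system of smooth equidimensional $E$-varieties $Y_K$, indexed by the compact open subgroups of $G(\Qp)$, with a Hecke action of $G(\Qp)$ making $Y_\infty=\varprojlim Y_K^\dia$ a $K$-torsor over $Y_K^\dia$, and with an equivariant map $\pi_{HT}:Y_\infty\to\Fl^\dia$ over $E$. We require the following.
\begin{itemize}
\item[(T1)] There are a small v-stack $\Ig$ over $\Bun_\mu$ and an isomorphism
$$Y_\infty\simeq\Ig\times_{\Bun}\Fl^\dia$$
over $\Fl^\dia$, equivariant for $G(\Qp)\times\phi^\Z$. On the right this group acts through the second factor.
\item[(T2)] For some torsion-free compact open subgroup $K_0$, the varieties $Y_{K,\Cp}$ with $K$ open and normal in $K_0$ are dense open subvarieties of projective varieties $\overline Y_K$. The transition maps extend to finite maps, the actions of $K_0/K$ extend, and $\pi_{HT}$ extends equivariantly to $\overline Y_\infty=\varprojlim\overline Y_K^\dia$.
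\end{itemize}
\end{defi}

Condition (T2) is automatic if the $Y_K$ are projective.

\subsection{Shimura varieties}\label{shimura}

Under the hypotheses of the theorem of the introduction, the varieties $Y_K=\mathrm{Sh}_{K^pK,E}$ form a tower. Here $\mu$ is the Hodge cocharacter or its inverse, according to conventions; this does not affect $\Gpl_\mu$.

Condition (T1) is the fibre product formula, as axiomatized by Kim. For Hodge type it is proved in \cite{Ki} on the entire Shimura variety, after \cite{Zh} and \cite{DHKZ1} on the good reduction locus. For abelian type it is proved in \cite{DHKZ2}. We use that result only in the compact case, where the good reduction locus is everything. As $K^p$ varies, the stacks $\Ig$ form a tower of finite \'etale coverings with an action of $\mathsf G(\mathbb A_f^p)$, compatibly with (T1). Condition (T2) holds for the minimal compactifications, by \cite[Theorem 1.5]{HJ}.

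\subsection{Hilbert--Siegel varieties}\label{HS}

Let $\mathsf F$ be a totally real field and $F=\mathsf F\otimes\Qp$. Let $\mathsf G^*\subset\Res_{\mathsf F/\Q}\mathrm{GSp}_{2g}$ be the subgroup where the similitude factor lies in $\mathbb G_m$. It carries the usual datum of Hodge type. Let $\mathrm{Sh}^*_{K^p}$ be the Shimura variety of infinite level at $p$, and $\Ig^*$ its Igusa stack. Put $G^*=\mathsf G^*_{\Qp}$ and $G=\Res_{F/\Qp}\mathrm{GSp}_{2g}$. Here $\Gpl_\mu=\Gpl$.

Let $\Lambda$ be the subgroup of the centre $F^\times$ generated by uniformizers of all the factors of $F$ but one. It is trivial when $F$ is a field. We let it act trivially on $\mathrm{Sh}^*_{K^p}$.

\begin{lemm}\label{induced}
The induced space $Y_\infty=\mathrm{Sh}^*_{K^p}\times^{G^*(\Qp)\Lambda}G(\Qp)$ comes from a tower for $(G,\mu)$.
\end{lemm}

\begin{proof}
The subgroup $G^*(\Qp)\times\Lambda$ is closed and cocompact in $G(\Qp)$. Each $Y_\infty/K$ is therefore a finite disjoint union of Shimura varieties for $\mathsf G^*$, and their minimal compactifications give (T2).

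Let $Q=G/G^*$. The $Q$-bundle attached to a point of $\Fl$ is canonically trivial, since $\mu$ factors through $G^*$. The reductions to $G^*$ of the corresponding $G$-bundle are thus parametrized by $Q(\Qp)=F^\times/\Qp^\times$. The group $G(\Qp)$ acts transitively on this set, with stabilizer $G^*(\Qp)$. Hence
$$\Ig^*\times_{\Bun}\Fl^\dia=\mathrm{Sh}^*_{K^p}\times^{G^*(\Qp)}G(\Qp).$$
Dividing by $\Lambda$ gives (T1) for $\Ig=\Ig^*\times B\Lambda$, which maps to $\Bun$ by central twisting.
\end{proof}

From now on we fix a tower.

\section{Recollections on the six functors modulo $p$}\label{six}

Let $C=\Cp^\flat$ and $\varpi=p^\flat$. All v-stacks, including $\Bun$ and $\Ig$, are henceforth base changed to $*=\Spd C$. A variety over $\Cp$ is identified with its diamond. For a small v-stack $Z$ over $*$, let $\D(Z)$ be Mann's category of $\varphi$-modules in solid almost $\O^+_Z/\varpi$-modules. Its unit object is $\un$. We use the following results.

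\begin{itemize}
\item[(D1)] $\D$ satisfies v-hyperdescent. On a totally disconnected $\Spa(R,R^+)$ it is the corresponding category of modules over $R^+/\varpi$. The functors $g^*,g_*$ exist for all maps. The functors $g_!,g^!$ exist for the \emph{$p$-fine} maps, and satisfy base change and the projection formula. All are compatible with forgetting $\varphi$. The $p$-fine maps include the \emph{bdcs} maps, and both classes are stable under composition and base change. Maps of rigid varieties, separated \'etale maps, proper quasi-pro-\'etale maps, and smooth maps of analytic adic spaces are bdcs. See \cite[Theorems 1.2.1, 1.2.4, \S\S3.5--3.6]{Ma} and \cite{HaM}.

\item[(D2)] One has $g_!=g_*$ if $g$ is proper and bdcs \cite[Theorem 1.2.4]{Ma}. If $K$ is profinite of finite $p$-cohomological dimension, for instance a torsion-free compact $p$-adic Lie group, then $g:Z\times BK\to Z$ is $p$-fine and $g_!=g_*$ \cite{HaM}. We call \emph{$\D$-proper} any composite of maps of these two kinds.

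\item[(D3)] Separated \'etale maps, and smooth maps of analytic adic spaces over $\Qp$, are $p$-cohomologically smooth; we say \emph{$\D$-smooth}. This is a property of the underlying map of v-stacks. It is tested after pullback to totally disconnected spaces, and is stable under composition and base change. For such a map, $g^!=g^!\un\otimes g^*$, and $g^!\un$ is invertible and compatible with base change. For a smooth variety of dimension $n$ over $\Cp$ one has $g^!\un\simeq\un[2n]$. See \cite[Theorems 1.2.5, 1.2.6, 1.2.8]{Ma}.

\item[(D4)] The functor $-\otimes\O^+/\varpi$ from overconvergent \'etale complexes of $\Fp$-sheaves to $\D(Z)$ is fully faithful. It identifies the perfect complexes with the perfect, that is dualizable, objects of $\D(Z)$ \cite[Theorem 1.2.7]{Ma}.
\end{itemize}

Passing to right adjoints in the base change formula and using (D3), one sees that pullback along a $\D$-smooth map commutes with $g_*$ for \emph{every} map $g$. We call this smooth base change.

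Let $g:Z\to S$ be $p$-fine and $A\in\D(Z)$. Put $\mathbb D(A)=\iHom(A,g^!\un)$. The object $A$ is \emph{suave over $S$} if, for every base change $g':Z'\to S'$ and every $N\in\D(S')$, the natural map
$$
\mathbb D(A)|_{Z'}\otimes g'^*N\longrightarrow\iHom(A|_{Z'},g'^!N)
$$
is an isomorphism. This is the analogue of universal local acyclicity. It has the following formal properties \cite[\S\S4.4--4.5]{HeM}.

\begin{itemize}
\item[(S1)] Suave objects are stable under cones, under base change in $S$, and under $\mathbb D$. On them $\mathbb D$ commutes with base change. If $g$ is $\D$-smooth, then $\un$ is suave.
\item[(S2)] Let $u:Z'\to Z$ be $\D$-smooth. If $A$ is suave over $S$, so is $u^*A$. The converse holds if $u$ is a v-cover.
\item[(S3)] Direct image under a $\D$-proper map over $S$ preserves suave objects. When $Z=S$, suave means dualizable.
\end{itemize}

\section{Separating the legs}

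\subsection{The space of legs}

Put
$$
S_L=\Big(\prod_{i\in I}\Spd L/\phi^\Z\Big)\times_{\Fp} *.
$$
Locally, a $T$-point of $S_L$ consists of an untilt of $T$ over each factor of $F\otimes L$, up to Frobenius. The group $\Gpl$ therefore acts on $S_L$, through $\Aut_F(F\otimes L)$. The $i$-th untilt defines a divisor $D_i$ of degree one on $X_{T,F}$. Let $S_L^\circ$ be the locus where the $D_i$ are pairwise disjoint. It is $\Gpl$-stable. It is open because the space of divisors of degree one is separated \cite[Proposition II.1.21]{FS}.

The diagonal
$$\Delta_L=(\Spd L/\phi^\Z)\times *\longrightarrow S_L$$
is $\Gamma_{\Qp}$-equivariant. It lands in $S_L^\circ$, since over it the $D_i$ are the components of the preimage of a divisor of $X_T$. The untilt $\Cp$ of $C$ defines a point $s_0:*\to\Delta_L$, compatibly in $L$.

\begin{lemm}\label{legs}
Every locally constant sheaf with finite stalks on $S_L$ becomes constant on some $S_{L'}$. The spaces $S_L$, $\Delta_L$ and $S_L^\circ$ are connected.
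\end{lemm}

\begin{proof}
Drinfeld's lemma for diamonds states that a product of connected spatial diamonds, taken modulo partial Frobenii, is connected, and that its profinite fundamental group is the product of those of the factors (\cite[Theorem 4.3.14]{Ke}, \cite{CKZ}; see also \cite[Lecture 16]{SW}). Apply it to copies of $\Spd L$ and one copy of $\Spd C$. It shows that $\Delta_L$ and $S_L$ are connected and that $\pi_1(S_L)=\Gamma_L^I$. The first assertion follows.

For $S_L^\circ$ we forget the legs one at a time. Each forgetful map is an open part of a base change of $\Spd L/\phi^\Z$, so it is universally open \cite[Proposition II.1.21]{FS}. Its fibre over a geometric point $\Spa C'$ of rank one is the complement of finitely many $C'$-points in $(\Spd L/\phi^\Z)\times\Spa C'$. The latter space has a pro-\'etale cover by the perfectoid punctured open disc over $C'$ \cite[\S II.2.1]{FS}. The preimage of the removed set consists of classical points. These are leaves of the Berkovich tree of the punctured disc, so their complement is nonempty and connected.

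Each forgetful map is thus a v-cover with connected geometric fibres. A locally constant function on $S_L^\circ$ descends step by step to $*$, and is therefore constant.
\end{proof}

\subsection{The family}

Choose an ordering $I=\{1,\dots,d\}$. Let $\mathrm{Hck}\to S_L$ be the stack of chains
$$
\E_0\dashrightarrow\E_1\dashrightarrow\cdots\dashrightarrow\E_d
$$
of $H$-bundles on $X_{T,F}$, where the $i$-th arrow is a modification of type $\mu_i$ along $D_i$. For $K$ compact open, the map $BK\to BG(\Qp)\subset\Bun$ is separated and \'etale \cite[Theorem III.2.4]{FS}. Let $P_K$ be the stack of chains together with a lift of $\E_0$ to $BK$. It has two maps
$$
a:P_K\longrightarrow\Bun\times S_L,\qquad b:P_K\longrightarrow S_L,
$$
where $a$ records $\E_d$.

\begin{lemm}\label{smooth}
The map $a$ is $\D$-smooth and universally open. If $K$ is torsion-free, $b$ is $\D$-proper.
\end{lemm}

\begin{proof}
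Let $\E$ be a bundle on $X_{T,F}$, and $T^\sharp$ an untilt over $L$ defining the divisor $D_i$. Since $\mu_i$ is minuscule, the modifications of $\E$ of type $\mu_i^{\pm1}$ along $D_i$ form the diamond of a flag variety over $T^\sharp$, twisted by the torsor $\E|_{T^\sharp}$. This is a smooth proper adic space over $T^\sharp$.

The two maps $\mathrm{Hck}\to\Bun\times S_L$ given by $\E_0$ and $\E_d$ are composites of $d$ such fibrations. They are therefore proper, bdcs, $\D$-smooth and universally open. The untilt changes from one fibration to the next, but by (D3) this does not matter. Finally, $P_K\to\mathrm{Hck}$ is separated and \'etale, and $b$ is the composite $P_K\to S_L\times BK\to S_L$.
\end{proof}

\begin{lemm}\label{newton}
The map $a$ factors through $\Bun_\mu\times S_L$.
\end{lemm}

\begin{proof}
The stack $P_K$ is connected, being the quotient by $K$ of an iterated flag bundle over $S_L$. The Kottwitz invariant is locally constant \cite[Theorem III.2.7]{FS}. That of $\E_d$ therefore has everywhere the value it has over $s_0$, which is the required one.

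For the Harder--Narasimhan point we may assume that $F$ is a field. In terms of $H$-bundles, the condition defining $\Bun_\mu$ is $\nu(\E_d)\le\sum_i\mu_i^\diamond$. Both sides are Galois invariant. It thus suffices to prove
$$\langle\chi,\nu(\E_d)\rangle\le\sum_i\langle\chi,\mu_i\rangle$$
for every Galois invariant dominant weight $\chi$ of $H$, the $\mu_i$ being taken dominant.

Choose a representation $V$ of $H$ over $F$ which over $\overline F$ is a multiple of the irreducible representation of highest weight $\chi$. The largest slope of $V(\E)$ is $\langle\chi,\nu(\E)\rangle$. We have
$$V(\E_i)\subset V(\E_{i-1})\big(\langle\chi,\mu_i\rangle D_i\big),$$
so this slope increases by at most $\langle\chi,\mu_i\rangle$ at the $i$-th step. It is zero for $\E_0$.
\end{proof}

\begin{defi}
We put $\Y_K=\Ig\times_{\Bun}P_K$. We write $\pi:\Y_K\to P_K$ for the projection, and $f=b\circ\pi:\Y_K\to S_L$.
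\end{defi}

Over $\Delta_L$, a chain is a single modification of type $\mu$ of $G$-bundles. So (T1) gives
\begin{equation}\label{diag}
\Y_K|_{\Delta_L}=(Y_{K,L}^\dia/\phi^\Z)\times *,\qquad \Y_K|_{s_0}=Y_{K,\Cp}.
\end{equation}

\section{Finiteness of the direct image under the Hodge--Tate period map}

Let $K_0$ be as in (T2). Let $P_0=[\Fl_{\Cp}/K_0]$ be the fibre of $P_{K_0}$ at $s_0$, and let $\pi_0:Y_{K_0,\Cp}\to P_0$ be the map induced by $\pi_{HT}$.

\begin{prop}\label{suave}
The object $\pi_{0*}\un$ is suave over $*$, and its formation commutes with every base change $T\to *$.
\end{prop}

\begin{proof}
Let $j:V\to Z$ be an open immersion, where $V$ is a smooth variety of dimension $n$ and $Z\to *$ is $p$-fine. By (D3) we have $\mathbb D(j_!\un)=j_*\un[2n]$. Moreover $j_!\un$ is suave if and only if the map
\begin{equation}\label{kunneth}
j_*\un\boxtimes N\longrightarrow(j\times\mathrm{id})_*(\un\boxtimes N)
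\end{equation}
is an isomorphism on $Z\times T$, for all $T$ and all $N\in\D(T)$.

\medskip
\noindent{\it First step: finite level.} We show that $j_!\un$ is suave for $j:Y_{K,\Cp}\to\overline Y_K$. By resolution of singularities and (S3), we may replace $\overline Y_K$ by a smooth compactification whose boundary $\bigcup_\alpha B_\alpha$ has strict normal crossings.

For a Zariski closed immersion $\iota$ with open complement $u$, there is a triangle $u_!\un\to\un\to\iota_*\un$. This can be checked after pullback to a strictly totally disconnected space. There the closed subset is stable under generalization, so it is a cofiltered intersection of open and closed subsets. The triangle is the filtered colimit of the split triangles attached to these subsets.

Tensor together the triangles attached to the $B_\alpha$. This writes $j_!\un$ as a finite extension of shifts of direct images of $\un$ from intersections of the $B_\alpha$. These intersections are smooth and proper, so (S1) and (S3) apply.

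\medskip
\noindent{\it Second step: infinite level.} For $K$ open and normal in $K_0$, put $Z_K=[\overline Y_\infty/K]$. Put $Z=Z_{K_0}$, and consider the maps
$$
e_K:Z_K\to Z,\qquad q_K:Z_K\to\overline Y_K,\qquad r:\overline Y_\infty\to Z,\qquad q=q_{K_0}.
$$
The map $e_K$ is finite \'etale. The map $\overline Y_\infty\to\overline Y_K$ is a limit of finite maps, so it is proper and quasi-pro-\'etale \cite[Proposition 13.6]{Sch}. The same then holds for $Z_K\to\overline Y_K\times BK$. Hence $q_K$ is $\D$-proper. It is an isomorphism over $Y_{K,\Cp}$.

Let $A$ be the cone of (\ref{kunneth}) for $j:Y_{K_0,\Cp}\to Z$. We omit the factor $T$ from the notation. By base change and the projection formula, $q_{K*}e_K^*A$ is the cone of (\ref{kunneth}) for $Y_{K,\Cp}\to\overline Y_K$. It vanishes by the first step. Therefore
$$q_*(A\otimes e_{K*}\un)=q_*e_{K*}e_K^*A=0.$$
We have $r_*\un=\varinjlim e_{K*}\un$. Indeed, after pullback to a totally disconnected space trivializing the torsor $r$, both sides are the locally constant functions on $K_0$. Since $q_*=q_!$ commutes with colimits, we obtain $(qr)_*r^*A=0$.

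After base change to a strictly totally disconnected space, $qr$ becomes a map of totally disconnected affinoids. By (D1) its direct image is then a restriction of scalars, which is conservative. So $r^*A=0$, and $A=0$ by v-descent. Thus $j_!\un$ is suave on $Z$.

\medskip
\noindent{\it Third step: conclusion.} By (S1), the object $j_*\un=\mathbb D(j_!\un)[-2n]$ is suave on $Z$, and its formation commutes with base change. By (T2), $\pi_0$ is the composite of $j$ with
$$Z\longrightarrow\overline Y_{K_0}\times P_0\longrightarrow P_0.$$
The first arrow is proper and quasi-pro-\'etale, because its pullback to $\overline Y_{K_0}\times\Fl_{\Cp}$ is the map from $\overline Y_\infty$. The second is proper and bdcs. We conclude by (S3) and proper base change.
\end{proof}

\section{The cohomology of the family is locally constant}

A finite discrete $K$-module $M$ defines a local system on $BK$, hence on $\Y_K$. We write $Rf_*$ for the direct image of v-sheaves, and keep $f_*$ for the direct image in $\D$.

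\begin{theo}\label{lisse}
Let $K$ be a compact open subgroup of $G(\Qp)$.
\begin{enumerate}
\item If $M$ has $p$-power order, each $R^kf_*M$ is locally constant on $S_L$, with finite stalks. Its stalk at $s_0$ is $H^k(Y_{K,\Qpb},M)$.
\item If $K$ is torsion-free, the map $Rf_*\Fp\otimes\O^+/\varpi\to Rf_*(\O^+/\varpi)$ is an almost isomorphism.
\end{enumerate}
\end{theo}

\begin{proof}
Assume first that $K$ is torsion-free and $M=\Fp$.

\medskip
\noindent{\it First step: descent to $\Bun_\mu$.} Let $\bar\pi:\Ig\to\Bun_\mu$ be the structure map, and put $B=\bar\pi_*\un$. The map $a_0:P_0\to\Bun_\mu$ is surjective on points. By Lemma \ref{smooth} it is a $\D$-smooth v-cover. By (T1) and smooth base change,
$$a_0^*B=\pi_{0*}\un,$$
and likewise after any base change $T\to *$. Since pullback along a v-cover is conservative, Proposition \ref{suave} shows that the formation of $B$ commutes with every base change $T\to *$.

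Now apply smooth base change to $a:P_K\to\Bun_\mu\times S_L$, using Lemmas \ref{smooth} and \ref{newton}. We find that $\pi_*\un$ is the pullback of $B$ to $P_K$, and that its formation commutes with every base change $T\to S_L$.

\medskip
\noindent{\it Second step: passage to the other fibres.} Consider
$$
P_0\times S_L\xleftarrow{\ u\ }P_0\times_{\Bun_\mu}P_K\xrightarrow{\ v\ }P_K.
$$
The map $u$ is a base change of $a$, so it is $\D$-smooth. The map $v$ is a base change of $a_0$, so it is a $\D$-smooth v-cover. We have
$$v^*\pi_*\un=u^*(\pi_{0*}\un\boxtimes\un),$$
since both sides are the pullback of $B$. The right side is suave over $S_L$, by Proposition \ref{suave}, (S1) and (S2). By the converse in (S2), $\pi_*\un$ is suave over $S_L$. Since $b$ is $\D$-proper, $f_*\un=b_*\pi_*\un$ is dualizable, and its formation commutes with base change.

\medskip
\noindent{\it Third step: return to \'etale sheaves.} By (D4), $f_*\un=\mathbb V\otimes\O^+/\varpi$ for a perfect complex $\mathbb V$ of $\Fp$-sheaves on $S_L$. For every $T\to S_L$, full faithfulness gives
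$$
R\Gamma(\Y_{K,T},\Fp)=R\mathrm{Hom}_{\D(\Y_{K,T})}(\un,\un)=R\mathrm{Hom}_{\D(T)}(\un,(f_*\un)|_T)=R\Gamma(T,\mathbb V).
$$
So $Rf_*\Fp=\mathbb V$. If we forget $\varphi$, the endomorphisms of $\un$ compute the v-cohomology of $\O^+/\varpi$ in the almost sense, by (D1). The same chain of equalities then gives (2).

\medskip
\noindent{\it Fourth step: general $K$ and $M$.} Locally constant v-sheaves with finite stalks are stable under kernels, cokernels and extensions. This gives local constancy when $K$ is torsion-free and acts trivially on $M$. In general, choose an open normal subgroup $K'$ with these two properties, and let $f'$ be the map at level $K'$. Local constancy follows from the spectral sequence
$$H^s(K/K',R^tf'_*M)\Longrightarrow R^{s+t}f_*M.$$
The stalk at $s_0$ is given by (\ref{diag}) and the comparison between algebraic and analytic \'etale cohomology in characteristic zero \cite[\S3.8]{Hu}.
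\end{proof}

\section{The plectic action}

\subsection{Construction}

Over $S_L^\circ$, a chain is the same as a single modification $\E_0\dashrightarrow\E_d$ along $\sum_i D_i$ which has type $\mu_i$ along each $D_i$. This description does not use the ordering of $I$. It depends only on the unordered family of the divisors with their types, and $\Gpl_\mu$ preserves this family. So the action of $\Gpl_\mu$ on $S_L^\circ$ lifts to $\Y_K|_{S_L^\circ}$, by leaving unchanged the modification, the point of $\Ig$ and the $K$-torsor.

Let $M$ be finite of $p$-power order. We obtain an action of the finite group $\Gpl_\mu/\Gamma_L^I$ on $H^0(S_L^\circ,R^kf_*M)$, compatible with enlarging $L$. By Theorem \ref{lisse} and Lemma \ref{legs}, the sheaf $R^kf_*M$ is constant for $L$ large. Since $S_L^\circ$ and $\Delta_L$ are connected, the restriction maps
\begin{equation}\label{eval}
H^0(S_L^\circ,R^kf_*M)\longrightarrow H^0(\Delta_L,R^kf_*M)\xrightarrow{\ s_0^*\ }H^k(Y_{K,\Qpb},M)
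\end{equation}
are then bijective. This defines a continuous action of $\Gpl_\mu$ on $H^k(Y_{K,\Qpb},M)$. It is independent of $L$ and of the ordering. Its restriction to $\Gamma_L^I$ is the monodromy of $R^kf_*M$ on $S_L$.

\subsection{Compatibility with the other actions}

\begin{theo}\label{action}
This action extends the usual action of $\Gamma_E$. It is functorial in $M$ and compatible with cup products. It commutes with restriction and trace between levels, and with the Hecke action of $G(\Qp)$.
\end{theo}

\begin{proof}
The first arrow of (\ref{eval}) is $\Gamma_E$-equivariant, and so is the first identification in (\ref{diag}). We must show that $s_0^*$ is equivariant. The functor $V\mapsto V^\dia/\phi^\Z$ on \'etale schemes over $Y_{K,L}$ gives a $\Gamma_E$-equivariant map
$$
H^k(Y_{K,L},M)\longrightarrow H^k\big((Y_{K,L}^\dia/\phi^\Z)\times *,M\big)\longrightarrow H^0(\Delta_L,R^kf_*M).
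$$
Its composite with $s_0^*$ is the pullback $H^k(Y_{K,L},M)\to H^k(Y_{K,\Qpb},M)$. This pullback is equivariant, and it is surjective for $L$ large because its target is finite. So $s_0^*$ is equivariant.

Maps of coefficients and cup products are defined on the sheaves $R^kf_*M$ and respect their equivariant structure. A change of level induces a finite \'etale map $\Y_{K'}\to\Y_K$, and $g\in G(\Qp)$ induces an isomorphism $\Y_K\to\Y_{g^{-1}Kg}$. These maps change only the level structure on $\E_0$, so they commute with $\Gpl_\mu$.
\end{proof}

Inverse limits give the action for $M$ finitely generated over $\Zp$. They also give a continuous action of $\Gpl_\mu\times G(\Qp)$ on
$$
\widetilde H^k=\varprojlim_m\varinjlim_KH^k(Y_{K,\Qpb},\Z/p^m).
$$
For a Shimura variety, the Hecke correspondences away from $p$ act through $\Ig$, so they too commute with $\Gpl_\mu$. With \S\ref{shimura}, this proves part (1) of the theorem of the introduction. Lemma \ref{induced} gives in the same way:

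\begin{coro}\label{hilbert}
With the notation of \S\ref{HS}, the Galois action on the cohomology of the finite union of Hilbert--Siegel varieties $Y_K$ extends to the whole of $\Gpl$, with the same compatibilities. The same holds for their completed cohomology.
\end{coro}

\section{Hodge--Tate decomposition of the partial actions}

Fix $L$ and put $V=H^k(Y_{K,\Qpb},\Qp)$. Let $\rho_i$ be the action on $V$ of the $i$-th factor of $\Gamma_L^I$.

\begin{theo}\label{HT}
The representation $\rho_i$ is de Rham, and $\rho_i\otimes\Cp$ is a direct sum of copies of the $\Cp(-j)$ with $0\le j\le n_i$.
\end{theo}

The proof occupies the rest of this section. We may shrink $K$, and so assume it torsion-free. The action does not depend on the ordering of $I$, so we may assume $i=1$.

Let $\chi$ be the cyclotomic character. Let $L_\cyc$ be the completion of $L(\mu_{p^\infty})$, and $\Gamma=\Gal(L(\mu_{p^\infty})/L)$. The subscript $\cyc$ denotes base change from $L$ to $L_\cyc$.

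We move the first leg and keep the others at $s_0$. This gives a map $\Spd L\times *\to S_L$. Its source is the diamond of the usual adic space covering the Fargues--Fontaine curve, with scalars extended to $L$. Let $U$ be a nonempty closed annulus in it. For $T$ affinoid perfectoid over $*$, the product $U_T=U\times_*T$ is the diamond of a sousperfectoid affinoid over $L$ which maps to $X_{T,F}$, and $U_{T,\cyc}$ is affinoid perfectoid \cite[\S II.1]{FS}.

Write $\Y=\Y_K\times_{S_L}U$. Let $\Oh$ be the structure sheaf of the untilt given by the first leg.

\subsection{First step: the Sen module lies in the cohomology of $\Oh$}

By d\'evissage and passage to the limit, Theorem \ref{lisse}(2) holds with $\O^+$ in place of $\O^+/\varpi$. Over $U_\cyc$, the sheaf $\Oh^+/p$ is the quotient of $\O^+$ by a pseudo-uniformizer, so the statement also holds for $\Oh^+/p$. By induction on $m$ we get almost isomorphisms
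$$R^kf_*(\Z/p^m)\otimes\Oh^+\longrightarrow R^kf_*(\Oh^+/p^m).$$
Pass to the limit and invert $p$. This gives $R^kf_*\Oh=\mathbb V\otimes\Oh$, where $\mathbb V$ is the pullback from $\Spd L$ of the local system attached to $\rho_1$.

Vector bundles for the v-topology are acyclic on the affinoid perfectoid space $U_\cyc$ \cite[Lecture 17]{SW}. We obtain a $\Gamma$-equivariant injection
$$
(V\otimes\Cp)^{\ker\chi}\hookrightarrow H^0(U_\cyc,\mathbb V\otimes\Oh)=H^k_v(\Y_\cyc,\Oh).
$$
By Sen \cite{Se}, the left side contains a $\Gamma$-stable subspace $D$, of finite dimension over $\Qp$, which spans $V\otimes\Cp$ over $\Cp$.

\subsection{Second step: choice of an element of $\Gamma$}

Put $L_m=L(\mu_{p^m})$. By Tate \cite[\S3.1]{Ta}, there is a constant $c\geq 1$ with the following property. For $m$ large and $\gamma$ a topological generator of $\Gal(L(\mu_{p^\infty})/L_m)$, there is a $\gamma$-stable decomposition
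$$L_\cyc=L_m\oplus L_m^\perp$$
such that $\gamma-1$ has an inverse of norm at most $c$ on $L_m^\perp$.

Put $c_j=\chi(\gamma)^{-j}$ for $0\le j\le n_1$. Let $Q\in\Qp[t]$ be the product of $\prod_j(t-c_j)$ and the characteristic polynomial of $\gamma$ on $D$. Take $m$ so large that every root $\alpha$ of $Q$ satisfies $|\alpha-1|<1/c$.

Say that a $\Qp[\gamma]$-module, or a sheaf of such modules, is \emph{of weight $j$} if it is a direct sum $N'\oplus N''$, where $\gamma=c_j$ on $N'$ and $Q(\gamma)$ is bijective on $N''$. Necessarily $N'=\ker Q(\gamma)$ and $N''=\mathrm{im}\,Q(\gamma)$. So every $\gamma$-linear map between such modules, of any weights, respects the decompositions. The property passes to filtered colimits, and for a sheaf it can be checked on stalks.

If $N$ is an $L$-Banach space with trivial action, then
\begin{equation}\label{weight}
N\widehat\otimes_LL_\cyc(-j)\ \text{ is of weight } j.
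\end{equation}
Indeed $\gamma=c_j$ on $N\otimes L_m(-j)$. For each root $\alpha$ of $Q$ we have $|\alpha/c_j-1|<1/c$. So $c_j\gamma-\alpha$ has a bounded inverse on $L_m^\perp$, after a finite extension of scalars. Hence $Q(\gamma)$ is bijective on $N\widehat\otimes L_m^\perp(-j)$.

\subsection{Third step: the Hodge--Tate spectral sequence along one leg}

Let $W$ be the v-stack classifying a point $y$ of $\Ig$ and a chain $\E_1\dashrightarrow\cdots\dashrightarrow\E_d=\bar\pi(y)$ with legs at $s_0$. Forgetting $\E_0$ gives a map $\Y\to W\times_*U$.

Let $T\to W$ be a map from an affinoid perfectoid space. It provides a bundle $\E_1$ on $X_{T,F}$, which we restrict to $U_T$. The modifications of $\E_1$ of type $\mu_1^{-1}$ along the moving leg form the diamond of a flag variety over $U_T$, twisted by $\E_1|_{U_T}$. The space $\Y\times_WT$ is \'etale over it. By \cite[Lemma 15.6]{Sch}, $\Y\times_WT$ is the diamond of an adic space $Z_T$ which is smooth of relative dimension $n_1$ over $U_T$.

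Let $\mathcal R^j$ be the sheaf on $|Z_T|$ associated with $Z'\mapsto H^j_v(Z'_\cyc,\Oh)$. A basis of open subsets is given by the affinoids $Z'$ which map to a relative torus over $U_T$ by a composite of rational embeddings and finite \'etale maps. For such a $Z'$, the space $Z'_\cyc$ has a toric chart over the perfectoid base $U_{T,\cyc}$. Its cohomology $\bigoplus_jH^j_v(Z'_\cyc,\Oh(j))$ is the exterior algebra over $\O(Z')\widehat\otimes_LL_\cyc$ on the Kummer classes of the $n_1$ coordinates. This is the computation of Faltings and Scholze; for a perfectoid base see \cite[\S2]{He}.

The Kummer classes are defined on $Z'$, so they are $\Gamma$-invariant. By (\ref{weight}), $\mathcal R^j$ is therefore of weight $j$ for $j\le n_1$. It is zero for $j>n_1$.

Choose a v-hypercover $T_\bullet\to W$ by disjoint unions of affinoid perfectoid spaces. There is a $\Gamma$-equivariant spectral sequence
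$$
E_2^{s,j}=H^s(|Z_{T_\bullet}|,\mathcal R^j)\Longrightarrow H^{s+j}_v(\Y_\cyc,\Oh).
$$
The decomposition of $\mathcal R^j$ is canonical, so it is compatible with the simplicial maps. Hence $E_2^{s,j}$ is of weight $j$. The differentials respect the decompositions, so $E_\infty^{s,j}$ is also of weight $j$. Thus $H^k_v(\Y_\cyc,\Oh)$ has a finite $\gamma$-stable filtration whose graded pieces are of weights $0,1,\dots,n_1$, each occurring once.

\subsection{Fourth step: conclusion}

Let $x$ be an element killed by $Q(\gamma)$ in the $j$-th step of this filtration. Its image in the graded piece is killed by $\gamma-c_j$. So $(\gamma-c_j)x$ lies in the preceding step, and it is still killed by $Q(\gamma)$. Since $Q(\gamma)$ kills $D$, it follows that $\prod_j(\gamma-c_j)$ kills $D$.

The $c_j$ are distinct. So $D$ is a direct sum of subspaces on which an open subgroup of $\Gamma$ acts by $\chi^{-j}$, with $0\le j\le n_1$. Hence $\rho_1$ is Hodge--Tate with the stated weights. The same holds for every $\rho_i$.

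By Theorem \ref{action}, the product of the $\rho_i$ is the usual action of $\Gamma_L$ on the \'etale cohomology of a variety. It is therefore de Rham (see \cite{Be} for this generality). By Lemma \ref{commuting} of the appendix, each $\rho_i$ is de Rham. This proves Theorem \ref{HT}, and with it part (2) of the theorem of the introduction. \qed

\begin{rema}
When $F=\Qp^d$, any action of $\Gamma_E$ extends for trivial reasons, by letting only one factor act. The bounds of Theorem \ref{HT} exclude this as soon as two of the $n_i$ are nonzero and the Shimura variety is compact, since its top cohomology has total weight $\sum_in_i$.
\end{rema}

\appendix

\section{Commuting Hodge--Tate representations}

\begin{lemm}\label{commuting}
Let $\rho_1,\dots,\rho_d$ be continuous actions of $\Gamma_L$ on a finite-dimensional $\Qp$-vector space $V$, whose images commute with one another. Suppose that each $\rho_i$ is Hodge--Tate and that $\rho=\rho_1\cdots\rho_d$ is de Rham. Then each $\rho_i$ is de Rham.
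\end{lemm}

\begin{proof}
We use Fontaine's functor $D_{\mathrm{pdR}}$ \cite{Fo}. It is a tensor functor from representations with integral Sen weights to filtered $L$-vector spaces with a nilpotent operator $N$. It is exact, and strictly so for the filtrations. A representation is de Rham if and only if $N=0$. It is Hodge--Tate if and only if $N(\mathrm{Fil}^r)\subset\mathrm{Fil}^{r+1}$ for all $r$.

Let $A'$ be the commutant of $\rho_1(\Gamma_L)$ in $\End(V)$, and let $A$ be the commutant of $A'$. Then $\rho_1$ takes values in $A$, and the other $\rho_i$ take values in $A'$. So conjugation by $\rho_1$ and conjugation by $\rho$ agree on $A$. For this action $A$ is de Rham, being a subrepresentation of $\End(V,\rho)$.

Let $N$ be the operator on $D_{\mathrm{pdR}}(V,\rho_1)$. It commutes with $A'$ by functoriality, so it lies in the algebra $D_{\mathrm{pdR}}(A)$. The nilpotent operator of $D_{\mathrm{pdR}}(A)$ is $[N,-]$, and it vanishes because $A$ is de Rham. So $N$ is central. By exactness, the centre of $D_{\mathrm{pdR}}(A)$ is $D_{\mathrm{pdR}}(Z)$, where $Z$ is the centre of $A$.

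The action on $Z$ is trivial, so $\mathrm{Fil}^1D_{\mathrm{pdR}}(Z)=0$. But $N$ lies in $\mathrm{Fil}^1$, since $\rho_1$ is Hodge--Tate. By strictness, $N=0$.
\end{proof}

\end{document}
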